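\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bE{\mathbb{E}}
\newcommand\bP{\mathbb{P}}
\newcommand\bQ{\mathbb{Q}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\hH{\widehat H}
\newcommand\LpC{L_p C^{\alpha/3,\alpha}_{x,v}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title[Nonuniqueness for kinetic KFP equations]{Nonuniqueness for kinetic Kolmogorov-Fokker-Planck equations with measurable coefficients}
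\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the martingale problem for a kinetic Kolmogorov-Fokker-Planck operator with bounded, measurable, uniformly elliptic coefficients can have more than one solution. This happens in every dimension $d\ge1$, even for a scalar coefficient that does not depend on the velocity. For $d\ge 2$ the coefficient can be a function of the position alone. We also prove that uniqueness holds for all coefficients of class $\LpC$ if and only if $\alpha p\ge2$. The same method gives nonuniqueness for uniformly parabolic equations in two space dimensions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}\label{sec1}

Let $d\ge1$, and write $z=(x,v)\in\bR^{2d}$ for the position and the velocity. This article is about uniqueness for the kinetic Kolmogorov-Fokker-Planck (KFP) operator
\begin{equation}\label{1.1}
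L=\partial_t+v\cdot D_x+a^{ij}(t,z)D_{v_iv_j}
\end{equation}
and for the Langevin equation that it generates,
\begin{equation}\label{1.2}
dX_t=V_t\,dt,\qquad dV_t=\sqrt{2a(t,X_t,V_t)}\,dW_t .
\end{equation}
Here $W$ is a $d$-dimensional Wiener process, and the matrix $a$ is bounded and uniformly elliptic. Reversing time turns $-L$ into the operator $P$ of \cite{DY_22}.

Dong and Yastrzhembskiy \cite{DY_22} proved global Schauder estimates and unique solvability for this operator when $a$ is measurable in $t$ and H\"older continuous in $(x,v)$, uniformly in $t$. It is important to know how much of this hypothesis is needed. In the Landau equation and related models, $a$ is a velocity average of the unknown. Its regularity in $v$ is then automatic, while its regularity in $x$ is hard to obtain, and Henderson and Wang \cite{HW} asked whether the latter can be dispensed with. H\"older estimates, the Harnack inequality, and the existence of solutions to \eqref{1.2} have recently been obtained for all measurable $a$ \cite{HZ}. This leaves the question of uniqueness.

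We prove three things. First, uniqueness fails without regularity in $x$, even if $a$ is constant in $v$. Second, the hypothesis of \cite{DY_22} can be weakened, as far as uniqueness is concerned, exactly down to the scale-invariant class $L_{2/\alpha}C^{\alpha/3,\alpha}_{x,v}$. Third, uniqueness fails for nondegenerate diffusions in the plane with time-dependent coefficients.

\subsection{Notation}
For $\alpha\in(0,1]$ we set
$$
[a(t)]_\alpha=\sup_{z\ne z'}\frac{|a(t,z)-a(t,z')|}{(|x-x'|^{1/3}+|v-v'|)^{\alpha}} .
$$
For $p\in[1,\infty]$, we write $a\in\LpC$ if $t\mapsto[a(t)]_\alpha$ belongs to $L_p(0,1)$. The class used in \cite{DY_22} corresponds to $p=\infty$. A function is \emph{smooth off a null set of times} if it is $C^\infty$ on $\{t\notin\cC\}$ for some compact set $\cC\subset[0,1]$ of Lebesgue measure zero.

We write $Z=(X,V)$. For processes, subscripts denote time and superscripts denote components. The letter $N$ stands for a constant whose value may vary between occurrences.

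\subsection{Main results}

\begin{assumption}\label{ass}
The function $a$ is Borel and takes values in symmetric matrices. For some $\delta\in(0,1)$, we have $\delta|\xi|^2\le a^{ij}\xi_i\xi_j\le\delta^{-1}|\xi|^2$ everywhere.
\end{assumption}

\begin{definition}\label{def}
A continuous process $Z$ on $[0,T]$ is a \emph{solution} of \eqref{1.2} if
\begin{equation}\label{1.3}
\varphi(Z_t)-\int_0^t(L\varphi)(s,Z_s)\,ds
\end{equation}
is a martingale for every $\varphi\in C_0^\infty(\bR^{2d})$. Solutions with the same law are identified.
\end{definition}

This is the usual notion of a weak solution. The laws $\mu_t$ of $Z_t$ solve the forward equation
\begin{equation}\label{1.4}
\partial_t\mu+v\cdot D_x\mu=D_{v_iv_j}(a^{ij}\mu)
\end{equation}
in the sense of distributions.

\begin{theorem}[Coefficients independent of the velocity]\label{thmA}
$(i)$ Let $d\ge1$, let $\alpha\in(0,1]$ and $p\ge1$ satisfy $\alpha p<1$, and let $\nu$ be a probability measure on $\bR^d\times\{|v|\le1\}$. There is a scalar function $A(t,x)$ with the following properties. The matrix $a=AI$ satisfies Assumption \ref{ass}, belongs to $\LpC$, and is smooth off a null set of times. Equation \eqref{1.2} has two solutions on $[0,1]$ with initial law $\nu$ and with different laws of $V_1$.

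$(ii)$ Let $d\ge2$. There are a scalar function $A(x)$ and a point $z_0$ such that $a=AI$ satisfies Assumption \ref{ass}, and \eqref{1.2} has two different solutions on $[0,2]$ starting from $z_0$.
\end{theorem}

\begin{remark}
The restriction $d\ge2$ in $(ii)$ is necessary. Let $d=1$ and $a=A(x)$, and use the clock $s=\int_0^tA(X_{t'})\,dt'$. In this clock $V/\sqrt2$ is a Wiener process and $\frac{d}{ds}\int_0^XA=V$. These relations determine $X$, then $t$, and hence the law of $Z$.
\end{remark}

\begin{remark}
For $a=A(t,x)I$, equation \eqref{1.4} reads $\partial_t\mu+v\cdot D_x\mu=\operatorname{div}_v(AD_v\mu)$. This is the linear equation behind the model of \cite{IM}, and it is in divergence form. Its finite energy solutions are H\"older continuous \cite{GIMV} and unique \cite{AIN}. By Theorem \ref{thmA} $(i)$, it can nevertheless have two nonnegative, mass-preserving distributional solutions with the same smooth initial density. At least one of them lies outside the energy class, as do Serrin's pathological solutions \cite{Se}.
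\end{remark}

\begin{theorem}[The sharp threshold]\label{thmB}
Let $d\ge1$, $\alpha\in(0,1]$, and $p\in[1,\infty]$.

$(i)$ If $\alpha p\ge2$ and $a\in\LpC$ satisfies Assumption \ref{ass}, then \eqref{1.2} has exactly one solution on $[0,1]$ for each initial law.

$(ii)$ If $\alpha p<2$, there is a scalar coefficient $a\in\LpC$, satisfying Assumption \ref{ass} and smooth off a null set of times, such that \eqref{1.2} has at least two solutions on $[0,1]$ for each initial law.

$(iii)$ If $\alpha p<2$ and $d\ge2$, then $(ii)$ also holds with a diagonal matrix $a=a(t,v)$ in place of a scalar, and the two solutions differ in the law of $V$. In particular, the martingale problem for the uniformly parabolic operator $\partial_t+a^{ij}(t,v)D_{v_iv_j}$ on $[0,1]\times\bR^2$ can have more than one solution.
\end{theorem}

The next corollary concerns classical solutions. We call a coefficient \emph{regular} if it satisfies Assumption \ref{ass} and all its derivatives in $z$ are bounded. For such a coefficient, the Schauder theory of \cite{DY_22} applies.

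\begin{corollary}\label{cor}
Let $a$ be the coefficient in Theorem \ref{thmA} $(i)$, where $\nu$ has a density. There is $g\in C_0^\infty(\bR^{2d})$ such that the following holds for the problem $Lu=0$, $u(1,\cdot)=g$.

$(i)$ There are two sequences of regular coefficients $a_n^\pm$, with the same $\delta$, both converging to $a$ almost everywhere, whose solutions satisfy
$$
\lim_{n\to\infty}\int u_n^+(0,z)\,\nu(dz)\ne\lim_{n\to\infty}\int u_n^-(0,z)\,\nu(dz).
$$

$(ii)$ Let $a_n(t,x)$ be the mollifications of $a$ in $x$, and let $u_n$ be the corresponding solutions. Then $\|D_v^2u_n\|_{L_q((0,1),L_\infty(\bR^{2d}))}\to\infty$ for every $q>1$.
\end{corollary}

\subsection{Related works}

\textit{Nondegenerate diffusions.} Consider $dV=\sqrt{2a(t,V)}\,dW$ with $a$ uniformly elliptic. Uniqueness in law holds if $a$ is continuous in $v$, uniformly in $t$. For measurable $a$, it holds if $d=1$, and if $d=2$ and $a$ does not depend on $t$. See \cite{SV}, and \cite{Kr_04} for further classes of coefficients. Nadirashvili \cite{Na} showed that uniqueness fails for $d\ge3$, and Safonov \cite{Sa} gave another proof. These are the works closest to ours. The idea of repeating a homogenization step on infinitely many scales, so that an ambiguity survives on a null set, comes from them.

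\textit{KFP equations with regular coefficients.} Schauder estimates for coefficients measurable in time were proved in \cite{BB,DY_22,HW}. The $L_p$ theory for coefficients with vanishing mean oscillation in $(x,v)$ is in \cite{DY_21}. Uniqueness for \eqref{1.2} with H\"older or continuous coefficients is due to Menozzi \cite{Me_11,Me_18} and Priola \cite{Pr}. The counterexamples in \cite{CM} are of a different kind: they come from a rough drift in a degenerate component.

\textit{KFP equations with measurable coefficients.} Hao and Zhang \cite{HZ} obtained a Krylov estimate, a Harnack inequality, H\"older estimates, and weak solutions of \eqref{1.2}. Kinetic Aleksandrov estimates are proved in \cite{LMM,LMMNSZ}. Dong and Wang \cite{DW} disproved the Schauder estimate without regularity in $x$ conjectured in \cite{HW}. Their examples have $a=I$, and the roughness lies in the free term or the zeroth-order coefficient, so they do not address rough leading coefficients or uniqueness.

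\subsection{Novelties of the present work}
For $d\ge3$, Nadirashvili's example gives a kinetic counterexample with $a=a(v)$. To our knowledge, no counterexample was known for $d\le2$, or in any dimension for a coefficient continuous in $v$. Theorem \ref{thmA} $(ii)$ has no nondegenerate analogue: there, a scalar time-independent coefficient is only a time change of a Wiener process. We also know of no earlier answer in the planar time-dependent case, which Theorem \ref{thmB} $(iii)$ settles.

Theorem \ref{thmB} $(i)$ is a variation on the frozen coefficient method (cf.\ \cite{BP,Me_11}) and is to be expected from \cite{DY_21}. It is included to show that $(ii)$ and $(iii)$ are sharp.

All the counterexamples have a small $\delta$. For coefficients independent of $v$, we leave the range $1\le\alpha p<2$ open. We make no claim about the nonlinear Landau equation.

\subsection{Strategy of the proof}
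Suppose that we may alter the diffusivity, by a bounded amount and in a nonanticipating way, on a set of times $E_n$ with $|E_n|\to0$. Every limit of such controlled processes solves \eqref{1.2}. It therefore suffices to design $a$ so that a control on $E_n$ changes the variance of $V_1$ by an amount independent of $n$.

The basic element is an amplifier on the time interval $[0,1]$. It has a very short \emph{window} near $t=0$, then a long wait with almost no diffusion, and finally a short burst of strong diffusion. The burst acts only on particles whose predicted final position $X_t+(1-t)V_t$ lies in a sparse periodic set. Changing the diffusivity in the window by factors $1\pm\kappa$ has almost no direct effect on the variance of $V_1$. However, it can change the probability of meeting the burst, and hence this variance, by factors close to $1\pm\frac32\kappa$. Since $\frac32>1$, we can fill the window with small copies of the amplifier, which supply the required control, and iterate.

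To remove the dependence on $v$, we replace the burst by thin spikes in the $(t,x)$-plane. A spike works as described only for velocities near a prescribed one, so each copy has to be tuned. The key observation is that only the particles heading for a spike need to be controlled, and \emph{the velocity of such a particle is almost determined by its position}. The copies in the window can thus be tuned to the right velocity by a function of $(t,x)$.

\subsection{Organization of the paper}
Section \ref{sec2} sets up the iteration and the passage to the limit. Section \ref{sec3} contains the amplification estimate. Theorem \ref{thmB}, whose construction is the simpler one, is proved in Section \ref{sec4}. Theorem \ref{thmA} is proved in Section \ref{sec5}, and Corollary \ref{cor} in Section \ref{sec6}.

\section{Auxiliary results}\label{sec2}

We use two standard inequalities, also in conditional form. If $Y$ is a continuous martingale with $Y_0=0$ and $\langle Y\rangle_T\le Q$ for a constant $Q$, then
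\begin{equation}\label{2.1}
\bP\big(\sup_{t\le T}|Y_t|\ge\gamma\big)\le2e^{-\gamma^2/(2Q)},\qquad \bE|Y_T|^3\le NQ^{3/2}.
\end{equation}

\textbf{Blocks.} Fix an integer $M\ge1$ and numbers $t_0\ge0$, $\tau>0$ with $t_1:=t_0+M\tau<1$. The \emph{root}, or block of generation $0$, is $[0,1)$. Its \emph{children} are the intervals
$$
[t_0+j\tau,\,t_0+(j+1)\tau),\qquad j=0,\dots,M-1,
$$
and their union $[t_0,t_1)$ is its \emph{window}. A block $B=[t_B,t_B+|B|)$ has the \emph{block coordinates}
$$
\big((t-t_B)/|B|,\ x/|B|^{3/2},\ v/|B|^{1/2}\big).
$$
This change of variables preserves the form of \eqref{1.2} and the values of the diffusivity. In these coordinates $B$ becomes $[0,1)$, which defines its window and its children. Let $E_n$ be the union of the blocks of generation $n$. Then $|E_n|=(M\tau)^n$.

We define a coefficient $a$ by prescribing it in each block, outside the window, in block coordinates. At the remaining times we put $a=I$. In our constructions, the complement of the window consists of at most three intervals, called \emph{pieces}. On each piece $a$ is smooth, and in block coordinates its ellipticity constant and its derivatives in $z$ are bounded independently of the block.

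Let $\cC$ be the closure of the set of endpoints of all blocks and pieces. For each $n$, all but finitely many of these endpoints lie in $\overline{E_n}$. Hence $\cC$ is a compact null set, and $a$ is smooth on $\{t\notin\cC\}$. Every point of $E_n$ is within $\tau^n$ of $\cC$.

\begin{lemma}\label{lem2.1}
If $p<\infty$ and $M\tau^{1-\alpha p/2}<1$, then $a\in\LpC$.
\end{lemma}

\begin{proof}
By scaling, $[a(t)]_\alpha\le N\tau^{-n\alpha/2}$ for $t\in E_n\setminus E_{n+1}$. Therefore
$$
\int_0^1[a(t)]_\alpha^p\,dt\le N\sum_{n\ge0}\big(M\tau^{1-\alpha p/2}\big)^n<\infty. \qedhere
$$
\end{proof}

\textbf{Rules.} A number $\kappa\in(0,1/4)$ will be fixed in Lemma \ref{lem3.1}. A \emph{rule of depth $n$} assigns a sign $\eps_B=\pm1$ to each block $B$ of generation at most $n$, as a Borel function of the path up to time $t_B$. It prescribes the diffusivity
$$
\sigma_t=\begin{cases}a(t,Z_t)&\text{if }t\notin E_n,\\ (1+2\eps_B\kappa)I&\text{if $t\in B$ and $B$ has generation $n$.}\end{cases}
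$$
Outside $E_n$, the function $\sqrt a$ is Lipschitz in $z$. Thus the system
\begin{equation}\label{2.2}
dX_t=V_t\,dt,\qquad dV_t=\sqrt{2\sigma_t}\,dW_t
\end{equation}
has a unique strong solution, obtained by solving it on finitely many consecutive intervals. We use the convention that the sign of $0$ is $+1$.

\begin{lemma}\label{lem2.2}
Let $\pi(t,z)$ be one of the coordinates $t$ or $x_2$, and let $\mathcal K\subset\bR$ be a compact null set. Let $a$ satisfy Assumption \ref{ass} and be continuous on $\{\pi\notin\mathcal K\}$. Let $Z^{(n)}$ solve \eqref{2.2} on $[0,T]$ with initial law $\nu$ and with diffusivities $\sigma^{(n)}$ obeying the bounds in Assumption \ref{ass}. Suppose that $\gamma_n\to0$ and
$$
\sigma^{(n)}_t=a(t,Z^{(n)}_t)\quad\text{whenever }\dist\big(\pi(t,Z_t^{(n)}),\mathcal K\big)>\gamma_n .
$$
Then a subsequence converges in law to a solution $Z$ of \eqref{1.2}, and along it
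\begin{equation}\label{2.3}
\bE\int_0^T(\sigma_t^{(n)})^{11}\,dt\to\frac12\,\bE|V^1_T-V^1_0|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The laws are tight by Kolmogorov's criterion. For any limit $Z$, we have $dX=V\,dt$, and $V-V_0$ is a continuous martingale. The quadratic variation of each component grows at a rate at least $2\delta$. By the occupation times formula, each component of $V_t$ is nonzero for a.e.\ $t$. A $C^1$ function whose derivative is nonzero a.e.\ spends zero time in any null set. So, for either choice of $\pi$, almost surely $\pi(t,Z_t)\notin\mathcal K$ for a.e.\ $t$.

This has two consequences. First, \eqref{1.3} is a bounded functional of the path that is continuous at almost every path of $Z$. Second, the time spent in a closed set is an upper semicontinuous functional, so the expected time that $\pi(t,Z^{(n)}_t)$ spends within $\gamma_n$ of $\mathcal K$ tends to zero. We can therefore pass to the limit in the martingale identity for $Z^{(n)}$. Finally, \eqref{2.3} follows from It\^o's isometry and the uniform integrability given by \eqref{2.1}.
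\end{proof}

\section{Estimate for the model equation}\label{sec3}

Fix $\phi\in C_0^\infty(-1,1)$ with $0\le\phi\le1$ and $\int\phi=1$. Let $m(\theta)=1/\cosh\theta$. Then
$$
|m''|\le m,\qquad m(\theta')\le e^{|\theta-\theta'|}m(\theta),\qquad \int m=\pi .
$$
Let $\Gamma_s$ be the centered Gaussian density on $\bR$ with variance $2s$. In this section and below, primes on functions of $(s,\theta)$ denote derivatives in $\theta$.

The next lemma provides strict subsolutions of the Bellman equation for a one-dimensional martingale whose diffusivity may be chosen in $[1-\kappa,1+\kappa]$. The factor $3/2$ in \eqref{3.3} is the amplification.

\begin{lemma}\label{lem3.1}
There are $S>0$, $\kappa\in(0,1/4)$, $\eta>0$, and smooth functions $H^\eps$, $\eps=\pm1$, on $[0,S]\times\bR$ such that
\begin{gather}
\partial_sH^\eps+(H^\eps)''+\kappa|(H^\eps)''|\ge\eta m,\label{3.1}\\
H^\eps(S,\cdot)=\eps\phi-\eta m,\label{3.2}\\
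\int_{\bR}H^\eps(0,\theta)\,d\theta\ge\eps+\tfrac32\kappa .\label{3.3}
\end{gather}
Moreover, $H^\eps$ and each of its derivatives are bounded in absolute value by a multiple of $m$.
\end{lemma}

\begin{proof}
Let $h(s,\cdot)=\Gamma_{S-s}*\phi$, so that $\partial_sh+h''=0$. Then
$$
\int_0^S\!\!\int_\bR|h''|\,d\theta\,ds=\int_0^S\!\!\int_\bR|\partial_sh|\,d\theta\,ds\ge\|\phi-\Gamma_S*\phi\|_{L_1}.
$$
The right-hand side tends to $2$ as $S\to\infty$. Fix $S$ for which it exceeds $7/4$. Choose $\psi\in C_0^\infty((0,S)\times\bR)$ with $\psi\ge0$, with $\psi<|h''|$ on the support of $\psi$, and with $\iint\psi>7/4$. Set
$$
f(s,\cdot)=\int_s^S\Gamma_{s'-s}*\psi(s',\cdot)\,ds' .
$$
Then $\partial_sf+f''=-\psi$, $f(S,\cdot)=0$, and $\int f(0,\cdot)>7/4$.

Take $\kappa\in(0,1/4)$ so small that $\kappa|f''|\le|h''|-\psi$ on the support of $\psi$. The function $H_0=\eps h+\kappa f$ satisfies
$$
\partial_sH_0+H_0''+\kappa|H_0''|=\kappa(|H_0''|-\psi)\ge0
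$$
everywhere. Finally, let
$$
H^\eps=H_0-\eta e^{3(S-s)}m,\qquad \pi\eta e^{3S}=\kappa/4 .
$$
The last term increases the left-hand side of \eqref{3.1} by at least $(3-1-\kappa)\eta m$. This gives \eqref{3.1}, and \eqref{3.2} and \eqref{3.3} are immediate. The last assertion holds because $h$, $f$, and their derivatives have Gaussian tails.
\end{proof}

The numbers $S,\kappa,\eta$ are fixed from now on.

\begin{lemma}\label{lem3.2}
There are $\Lambda\ge4$ and $S_0>0$ such that the periodic functions
$$
\Phi(\theta)=\Lambda\sum_{l\in\bZ}\phi(\theta+l\Lambda),\qquad \hH^\eps(s,\theta)=\Lambda\sum_{l\in\bZ}H^\eps(s,\theta+l\Lambda)
$$
satisfy $0\le\Phi\le\Lambda$, $\hH^\eps(S,\cdot)\le\eps\Phi$, and
\begin{gather}
\partial_s\hH^\eps+(\hH^\eps)''+\kappa|(\hH^\eps)''|\ge-\kappa/(10S),\label{3.4}\\
\Gamma_s*\hH^\eps(0,\cdot)\ge\eps+\tfrac75\kappa\quad\text{for }s\ge S_0/2 .\label{3.5}
\end{gather}
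\end{lemma}

\begin{proof}
The first two bounds are clear. For $|\theta|\le\Lambda/2$, the terms with $l\ne0$ contribute $O(\Lambda e^{-\Lambda/2})$ to $\hH^\eps$ and to its derivatives. So \eqref{3.4} follows from \eqref{3.1} if $\Lambda$ is large. As $s\to\infty$, the left-hand side of \eqref{3.5} converges uniformly to the mean of $\hH^\eps(0,\cdot)$, which is the integral in \eqref{3.3}.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec4}

\subsection{The counterexamples}
Let $\Lambda$ and $S_0$ be as in Lemma \ref{lem3.2}. For an integer $M$ and a large number $k$, to be chosen in this order, put
$$
\Delta s=S/M,\quad \tau=k^{-2}\Delta s,\quad t_0=k^{-2}S_0,\quad t_1=k^{-2}(S_0+S),\quad \ell=k^{-4}.
$$
We treat a kinetic and a parabolic case together. Each block has two indices $i,i'$, a phase $\Theta$, and a weight $\chi$, defined in block coordinates.
\begin{itemize}
\item[(K)] $d=1$. Here $i=i'=1$, $\Theta=k(x+(1-t)v)$, and $\chi(t)=1-t$.
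\item[(P)] $d=2$. Here $(i,i')=(1,2)$ in even generations and $(i,i')=(2,1)$ in odd ones, $\Theta=kv_{i'}$, and $\chi=1$.
\end{itemize}
In both cases the index $i$ of a child is the index $i'$ of its parent. Along a solution of \eqref{2.2}, the process $\Theta_t=\Theta(t,Z_t)$ satisfies
$$
d\Theta_t=k\chi(t)\,dV_t^{i'} .
$$
In each block we set
$$
a=\begin{cases}I,&0\le t<t_0,\\ \ell I,&t_1\le t<1-\ell,\\ \ell I+\ell^{-1}\Phi(\Theta)\,e_i\otimes e_i,&1-\ell\le t<1.\end{cases}
$$
In case (P), $a$ is diagonal and does not depend on $x$.

The rule of depth $n$ is as follows. The sign of the root is given. In a block of generation less than $n$ with sign $\eps$, write $s_j=j\Delta s$ and $\theta_j=\Theta_{t_0+j\tau}$. Its $j$th child receives the sign of $(\hH^\eps)''(s_j,\theta_j)$. Let $Z$ solve \eqref{2.2} with any initial law, and let $\cF_t$ be the filtration generated by $Z_0$ and $W$.

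\begin{proposition}\label{prop4.1}
One can fix $M$ so that the following holds for all sufficiently large $k$ and all $n$. For each block $B$ of generation at most $n$, in its coordinates,
\begin{equation}\label{4.1}
\int_0^1|\sigma_t|\,dt\le2\Lambda,\qquad \eps_B\,\bE\Big[\int_0^1\sigma_t^{ii}\,dt\,\Big|\,\cF_{t_B}\Big]\ge\eps_B+\kappa .
\end{equation}
Here $|\sigma_t|$ is the operator norm.
\end{proposition}

\begin{proof}
We use downward induction on the generation. In generation $n$ both claims are obvious. Assume them for the children of $B$. We write $\eps=\eps_B$ and $\hH=\hH^\eps$, and we condition on $\cF_{t_B}$ throughout. The constants $N$ do not depend on $M$, $k$, $n$, or $B$.

For large $k$, the first claim follows from
$$
\int_0^1|\sigma_t|\,dt\le t_0+2\Lambda M\tau+\ell+\Lambda\le2\Lambda .
$$

\textit{Step 1: before the window.} The increment $\theta_0-\Theta_0$ is centered Gaussian. Its variance is $2k^2\int_0^{t_0}\chi^2\,dt\ge S_0$. By \eqref{3.5},
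\begin{equation}\label{4.2}
\bE\hH(0,\theta_0)\ge\eps+\tfrac75\kappa .
\end{equation}

\textit{Step 2: the window.} Let $B_j$ be the $j$th child, and let $\bE_j$ denote the conditional expectation at its initial time. Set
$$
\mu_j=\tau^{-1}\bE_j\int_{B_j}\sigma_t^{i'i'}\,dt,\qquad \zeta_j=\theta_{j+1}-\theta_j .
$$
By the induction hypothesis, the quadratic variation of $\Theta$ over $B_j$ is at most $4\Lambda\Delta s$. Also, $|\chi^2-1|\le2t_1$ in the window. Hence
$$
\bE_j\zeta_j=0,\qquad |\bE_j\zeta_j^2-2\mu_j\Delta s|\le Nk^{-2}\Delta s,\qquad \bE_j|\zeta_j|^3\le N(\Delta s)^{3/2}.
$$
By the induction hypothesis and the choice of the sign of $B_j$,
$$
\mu_j\hH''(s_j,\theta_j)\ge\hH''(s_j,\theta_j)+\kappa|\hH''(s_j,\theta_j)| .
$$
Taylor's formula and \eqref{3.4} now give
$$
\bE_j\hH(s_{j+1},\theta_{j+1})-\hH(s_j,\theta_j)\ge-\Delta s\Big(\frac{\kappa}{10S}+NM^{-1/2}+Nk^{-2}\Big).
$$
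We sum over $j$ and use \eqref{4.2} to obtain
\begin{equation}\label{4.3}
\eps\,\bE\Phi(\Theta_{t_1})\ge\bE\hH(S,\theta_M)\ge\eps+\tfrac{13}{10}\kappa-N(M^{-1/2}+k^{-2}).
\end{equation}

\textit{Step 3: the burst.} The quadratic variation of $\Theta$ over $[t_1,1]$ is at most $2k^2(\ell+\ell^2\Lambda)$ in case (K), and at most $2k^2\ell$ in case (P). Both are $O(k^{-2})$. Thus $\bE|\Phi(\Theta_t)-\Phi(\Theta_{t_1})|\le N/k$ for $t\ge t_1$. Furthermore,
$$
0\le\int_0^1\sigma_t^{ii}\,dt-\ell^{-1}\int_{1-\ell}^1\Phi(\Theta_t)\,dt\le t_0+2\Lambda M\tau+\ell\le Nk^{-2}.
$$
Combined with \eqref{4.3}, this yields
$$
\eps\,\bE\int_0^1\sigma_t^{ii}\,dt\ge\eps+\tfrac{13}{10}\kappa-N(M^{-1/2}+k^{-1}).
$$
It remains to take $M$ large, and then $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB} $(ii)$ and $(iii)$]
Fix $M$ as in Proposition \ref{prop4.1}. Since $\alpha p<2$ and $\tau\to0$ as $k\to\infty$, we can choose $k$ so large that Lemma \ref{lem2.1} applies as well.

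Give the root the sign $+1$ or $-1$, let $n\to\infty$, and apply Lemma \ref{lem2.2} with $\pi=t$, $\mathcal K=\cC$, and $\gamma_n=\tau^n$. By \eqref{4.1} and \eqref{2.3}, we obtain two solutions with the given initial law. For one of them $\bE|V_1^1-V_0^1|^2\ge2(1+\kappa)$, and for the other $\bE|V_1^1-V_0^1|^2\le2(1-\kappa)$.

In higher dimensions we drive the extra components by independent Wiener processes. In case (K) they have the same scalar diffusivity as the first component. In case (P) they have diffusivity $1$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{thmB} $(i)$]
Let $K(t)=[a(t)]_\alpha$, so that $K\in L_{2/\alpha}(0,1)$. Let $a_n$ be mollifications of $a$ in $z$. They are regular, $[a_n(t)]_\alpha\le K(t)$, and
$$
\rho_n(t):=\sup_z|a_n(t,z)-a(t,z)|\to0\quad\text{boundedly for a.e. }t .
$$
The solutions of \eqref{1.2} with the coefficients $a_n$ are tight. Since $a(t,\cdot)$ is continuous for a.e.\ $t$, every limit is a solution for $a$. This proves existence.

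Fix $T\le1$ and $g\in C_0^\infty(\bR^{2d})$. Let $u_n$ solve $Lu_n=0$, $u_n(T,\cdot)=g$, with the coefficient $a_n$. By the classical theory of equations with smooth coefficients (see \cite[Chapter 2]{Kr_80}), $u_n$ is absolutely continuous in $t$, and its derivatives in $z$ are bounded and continuous. Put $G_n(t)=\sup_z|D_v^2u_n(t,z)|$. We claim that, with $N$ independent of $n$,
\begin{equation}\label{4.4}
G_n(t)\le N\|g\|_{C^2}+N\int_t^T(s-t)^{\alpha/2-1}K(s)G_n(s)\,ds .
\end{equation}

Fix $(t,x,v)$, and freeze the coefficient along the free trajectory:
$$
\bar a(s)=a_n(s,x+(s-t)v,v),\qquad F=(a_n^{ij}-\bar a^{ij})D_{v_iv_j}u_n .
$$
The solution of \eqref{1.2} with the coefficient $\bar a$ that starts from $z'=(x',v')$ at time $t$ is
$$
\bar Z_s=(x'+(s-t)v',v')+\xi_s ,
$$
where $\xi_s=(\xi_s^x,\xi_s^v)$ is a centered Gaussian vector that does not depend on $z'$. By It\^o's formula,
$$
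u_n(t,z')=\bE g(\bar Z_T)+\int_t^T\bE F(s,\bar Z_s)\,ds .
$$
The covariance of $((s-t)^{-3/2}\xi_s^x,(s-t)^{-1/2}\xi_s^v)$ lies between $N^{-1}I$ and $NI$. In these scaled variables, a unit change of $v'$ shifts the mean by $\sqrt2\,(s-t)^{-1/2}$. Differentiating the Gaussian density twice, we find that at $z'=(x,v)$
$$
|D^2_{v'}\bE F(s,\bar Z_s)|\le\frac N{s-t}\big(\bE|F(s,\bar Z_s)|^2\big)^{1/2}.
$$
At this point $|F(s,\bar Z_s)|\le NK(s)G_n(s)(|\xi^x_s|^{1/3}+|\xi_s^v|)^\alpha$. The last factor has $L_2$ norm at most $N(s-t)^{\alpha/2}$, and \eqref{4.4} follows.

The fractional integral of order $\alpha/2$ maps $L_{q}$ to $L_4$, where $1/q=1/4+\alpha/2<1$. So \eqref{4.4} and H\"older's inequality give
$$
\|G_n\|_{L_4(t,T)}\le N\|g\|_{C^2}+N\|K\|_{L_{2/\alpha}(t,T)}\|G_n\|_{L_4(t,T)} .
$$
Hence there is $\gamma>0$, independent of $T$, $g$, and $n$, such that $\sup_n\|G_n\|_{L_4(t,T)}<\infty$ whenever $T-t\le\gamma$.

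Now let $Z$ be any solution for $a$, with natural filtration $\cF_t$. By It\^o's formula,
\begin{equation}\label{4.5}
\big|\bE[g(Z_T)\,|\,\cF_t]-u_n(t,Z_t)\big|\le N\int_t^T\rho_n(s)G_n(s)\,ds .
\end{equation}
If $T-t\le\gamma$, the right-hand side tends to zero. The functions $u_n$ do not depend on $Z$. By induction along a partition of mesh at most $\gamma$, the initial law determines all finite-dimensional distributions of $Z$.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec5}

\subsection{The coefficient and the rule}
Let $d=1$. Fix $\beta\in(0,1/20]$. For a large number $r$, put
\begin{equation}\label{5.1}
\begin{gathered}
\Lambda=r^{2-2\beta},\qquad b=r/\Lambda=r^{-1+2\beta},\qquad \ell=r^{-3},\\
M=\lceil r^{2-\beta}\rceil,\qquad \Delta s=S/M,\qquad \tau=b^2\Delta s,\qquad t_0=0,\qquad t_1=Sb^2 .
\end{gathered}
\end{equation}
Lemma \ref{lem3.2} and the value of $\Lambda$ chosen there play no role in this section. Note that
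\begin{equation}\label{5.2}
\Lambda t_1=Sr^{2\beta},\qquad \Lambda\Delta s\le Sr^{-\beta},\qquad r\sqrt{\Delta s}\ge\sqrt{S/2}\,r^{\beta/2}.
\end{equation}

The coefficient will be random. Each block $B$ carries a \emph{shift} $\omega_B$, and the shifts are independent and uniformly distributed on $[0,r)$. Each block also carries a \emph{tuning} $w=w_B:\bR\to\bR$. This is a function with Lipschitz constant at most $1/16$, determined by the shifts of the ancestors of $B$. The root has the tuning $w=0$.

In the coordinates of $B$, let $y_l=\omega_B+lr$ for $l\in\bZ$, and set
\begin{equation}\label{5.3}
A(t,x)=\ell+1_{t\ge1-\ell}\,\frac\Lambda\ell\sum_{l\in\bZ}\phi\Big(\frac{x-y_l+(1-t)w(y_l)}b\Big),\qquad t_1\le t<1 .
\end{equation}
The $l$th term is a \emph{spike} of width $2b$, which travels with velocity $w(y_l)$ and arrives at $y_l$ at time $1$. The spikes have disjoint supports. Hence $\ell\le A\le\ell+\Lambda/\ell$, and the derivatives of $A$ in $x$ are bounded independently of the shifts and the tunings.

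We now define the tuning of the child that ends at time $t'\le t_1$. Let
$$
C_l=\Big\{x':\Big|\frac{y_l-x'}{1-t'}-w(y_l)\Big|\le\frac r4\Big\},\qquad \widetilde w(x')=\frac{y_l-x'}{1-t'}\quad\text{for }x'\in C_l .
$$
Thus $\widetilde w(x')$ is the velocity that carries a particle from $(t',x')$ to $(1,y_l)$. The intervals $C_l$ have length at most $r/2$, and consecutive centers are at least $15r/16$ apart. So the gaps have length at least $7r/16$. The values of $\widetilde w$ at the two ends of a gap differ by at most $9r/16$. Extending $\widetilde w$ linearly across the gaps, we get a function with Lipschitz constant at most $2$. The tuning of the child is $\widetilde w$ written in the child's coordinates, that is,
$$
y\mapsto\tau^{-1/2}\widetilde w(\tau^{3/2}y).
$$
Its Lipschitz constant is at most $2\tau\le1/16$, as required.

Next we define the rule of depth $n$. The sign of the root is given. Consider a block of generation less than $n$ with sign $\eps$, and let $(x,v)$ be the state at its initial time, in its coordinates. Let $y_*$ be the point $y_l$ nearest to $x+v$, the smaller one in case of a tie. Put
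$$
\Theta_t=\frac{X_t+(1-t)V_t-y_*}b,\qquad s_j=j\Delta s,\qquad \theta_j=\Theta_{j\tau}.
$$
The $j$th child receives the sign of
$$
c_j=(H^\eps)''(s_j,\theta_j)-r^{-\beta/5}m(\theta_j).
$$
We say that a block is \emph{entered in tune} if its initial state satisfies
\begin{equation}\label{5.4}
|v-w(x+v)|\le r/8 .
\end{equation}

For part $(ii)$ of the theorem, we have to allow a small perturbation of the prescribed diffusivity.

\begin{definition}\label{def5.1}
Let $(X,V)$ be a continuous process on $[0,1]$, defined on a probability space that carries the shifts. For a block $B$, let $\cG_B$ be generated by the path up to time $t_B$ and by the shifts of all blocks other than $B$ and its descendants. The process \emph{follows the rule of depth $n$} if the following hold.
\begin{itemize}
\item[(R1)] We have $dX=V\,dt$, and $V-V_0$ is a martingale in the filtration generated by the path and all the shifts. Moreover, $d\langle V\rangle_t=2q_t\,dt$ with $q_t=\lambda_t\sigma_t$, where $\sigma_t$ is prescribed by the rule and $|\lambda_t-1|\le\kappa/10$.
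\item[(R2)] For each block $B$, the shift $\omega_B$ is independent of $\cG_B$.
\end{itemize}
\end{definition}

The strong solution of \eqref{2.2}, with $(Z_0,W)$ independent of the shifts, follows the rule with $\lambda=1$. Indeed, its path up to time $t$ involves only the shifts of blocks that begin before $t$.

Note that the tuning, the sign, and the initial state of $B$ are $\cG_B$-measurable. Note also that $\cG_B\subset\cG_{B'}$ if $B'$ is a child of $B$.

\subsection{The main estimate}

\begin{proposition}\label{prop5.2}
There is $r_0=r_0(\beta)$ such that the following holds for all $r\ge r_0$ and all $n$. Let $(X,V)$ follow the rule of depth $n$. Then, for each block $B$ of generation at most $n$, in its coordinates:
\begin{itemize}
\item[(a)] $\int_0^1q_t\,dt\le2\Lambda$;
\item[(b)] $\bE\big[\int_0^1q_t\,dt\,\big|\,\cG_B\big]\le r^{3/2}$;
\item[(c)] $\eps_B\,\bE\big[\int_0^1q_t\,dt\,\big|\,\cG_B\big]\ge\eps_B+\kappa$ on the event that $B$ is entered in tune.
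\end{itemize}
\end{proposition}

\begin{proof}
We again use downward induction. In generation $n$ we have $q_t=\lambda_t(1+2\eps_B\kappa)$, and all the claims hold. Assume them for the children $B_0,\dots,B_{M-1}$ of $B$.

We condition on $\cG_B$ throughout. Thus the initial state $(x,v)$, the tuning $w$, and the sign $\eps$ are fixed, and $\omega_B$ is uniformly distributed. Write $H=H^\eps$. A quantity is called \emph{negligible} if it is $O(e^{-r^c})$ for some $c>0$. Multiplication by a power of $r$ preserves this property. All constants, and all terms $o(1)$ as $r\to\infty$, are uniform in $n$, $B$, $(x,v)$, and $w$.

\textit{Step 1: proof of} (a) \textit{and} (b). By (a) for the children and \eqref{5.3},
$$
\int_0^1q_t\,dt\le2\Lambda t_1+\tfrac{11}{10}(\ell+\Lambda)\le2\Lambda .
$$
This is (a). In the same way, by \eqref{5.2},
$$
\int_0^{1-\ell}q_t\,dt\le2\Lambda t_1+2\ell\le Nr^{2\beta}.
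$$
By \eqref{2.1}, outside an event of negligible probability,
\begin{equation}\label{5.5}
\sup_{t\le1-\ell}|V_t-v|\le r^{1/4},\qquad \sup_{t\le1}|V_t-v|\le r,\qquad \sup_{t\le1}|X_t-x-tv|\le2r^{1/4}.
\end{equation}
The third bound follows from the first two.

Fix $t\in[1-\ell,1)$. If \eqref{5.5} holds and $X_t$ lies in the $l$th spike, then
$$
|x+tv-y_l+(1-t)w(y_l)|\le3r^{1/4}.
$$
The function $y\mapsto y-(1-t)w(y)$ increases with slope at least $1/2$. So this inequality confines $y_l$ to a fixed interval of length at most $12r^{1/4}$. The probability that this interval contains one of the points $y_l$ is at most $12r^{-3/4}$. Consequently,
$$
\bE\int_0^1q_t\,dt\le Nr^{2\beta}+N\Lambda r^{-3/4}\le r^{3/2},
$$
which is (b).

In the remaining steps we assume \eqref{5.4}. Since $|x+v-y_*|\le r/2$, we then have
\begin{equation}\label{5.6}
|v-w(y_*)|\le r/8+r/32<r/6 .
\end{equation}

\textit{Step 2: the relevant children are entered in tune.} We claim that $B_j$ is entered in tune if
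\begin{equation}\label{5.7}
|\theta_j|\le r^{\beta/4}\quad\text{and}\quad|V_{j\tau}-v|\le r^{1/4}.
\end{equation}
Let $t'=(j+1)\tau$ and $x'=X_{j\tau}+\tau V_{j\tau}$. By the definition of $\Theta$,
\begin{equation}\label{5.8}
\frac{y_*-x'}{1-t'}=V_{j\tau}-\frac{b\theta_j}{1-t'} .
\end{equation}
By \eqref{5.6} and \eqref{5.7}, this number is within $r/6+r^{1/4}+1\le r/4$ of $w(y_*)$. So $x'$ lies in the interval $C_l$ that belongs to $y_*$, and the left-hand side of \eqref{5.8} equals $\widetilde w(x')$. Using \eqref{5.2}, we get
$$
|V_{j\tau}-\widetilde w(x')|\le2br^{\beta/4}\le br\sqrt{\Delta s}/8=\tau^{1/2}r/8 .
$$
In the coordinates of $B_j$, this is exactly \eqref{5.4}.

\textit{Step 3: the window.} Let $\bE_j=\bE[\,\cdot\,|\,\cG_{B_j}]$, and set
$$
\mu_j=\tau^{-1}\bE_j\int_{B_j}q_t\,dt,\qquad m_j=m(\theta_j),\qquad D_j=\bE_jH(s_{j+1},\theta_{j+1})-H(s_j,\theta_j).
$$
Since $d\Theta_t=b^{-1}(1-t)\,dV_t$, It\^o's formula gives
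\begin{equation}\label{5.9}
D_j=b^{-2}\,\bE_j\int_{B_j}\big(\partial_sH+(1-t)^2q_tH''\big)(t/b^2,\Theta_t)\,dt .
\end{equation}
By (a) for $B_j$ and \eqref{5.2}, the quadratic variation of $\Theta$ over $B_j$ is at most $4\Lambda\Delta s\le4Sr^{-\beta}$. Hence, outside an event of negligible conditional probability, $|\Theta_t-\theta_j|\le r^{-\beta/4}$ on $B_j$. When this holds, the bounds on the derivatives of $H$ in Lemma \ref{lem3.1} imply, for large $r$,
$$
\partial_sH(t/b^2,\Theta_t)\ge\partial_sH(s_j,\theta_j)-r^{-\beta/5}m_j,\qquad (1-t)^2H''(t/b^2,\Theta_t)\ge c_j .
$$
The exceptional event contributes a negligible amount to \eqref{5.9}, by (a) for $B_j$. Since $q_t\ge0$, we conclude that
\begin{equation}\label{5.10}
D_j\ge\Delta s\big(\partial_sH(s_j,\theta_j)-r^{-\beta/5}m_j+\mu_jc_j\big)-\mathfrak e ,
\end{equation}
where $\mathfrak e$ is a negligible constant. There are three cases.

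Suppose first that \eqref{5.7} holds. By Step 2, (c) applies to $B_j$, whose sign is that of $c_j$. Therefore
$$
\mu_jc_j\ge c_j+\kappa|c_j|\ge(H''+\kappa|H''|)(s_j,\theta_j)-2r^{-\beta/5}m_j .
$$
By \eqref{3.1}, the expression in parentheses in \eqref{5.10} is at least $(\eta-3r^{-\beta/5})m_j\ge0$.

Suppose next that $|\theta_j|>r^{\beta/4}$. That expression is bounded in absolute value by $N\Lambda m_j$, which is now negligible.

In the last case, $|V_{j\tau}-v|>r^{1/4}$. This event has negligible probability by \eqref{5.5}, and the expression is bounded in absolute value by $N\Lambda$.

Taking expectations and summing over $j$, we find that $\bE H(S,\Theta_{t_1})\ge\bE H(0,\Theta_0)$ up to a negligible error. The variable $\Theta_0=(x+v-y_*)/b$ is uniformly distributed on $[-\Lambda/2,\Lambda/2]$. Thus, by \eqref{3.3},
\begin{equation}\label{5.11}
\Lambda\,\bE H(S,\Theta_{t_1})\ge\int_{-\Lambda/2}^{\Lambda/2}H(0,\theta)\,d\theta-o(1)\ge\eps+\tfrac32\kappa-o(1).
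\end{equation}

\textit{Step 4: the spikes.} Let
$$
\mathcal R=\int_{1-\ell}^1\big(A(t,X_t)-\ell\big)\,dt .
$$
The quadratic variation of $\Theta$ over $[t_1,1]$ is at most $4b^{-2}(\ell+\ell^2\Lambda)\le8/r$. So, outside an event of negligible probability, we have both \eqref{5.5} and $|\Theta_t-\Theta_{t_1}|\le r^{-1/4}$ for $t\ge t_1$. Assume that these bounds hold, and let $t\in[1-\ell,1)$.

If $y_l\ne y_*$, then $|x+v-y_l|\ge r/2$, and \eqref{5.4} gives $|v-w(y_l)|\le r+|x+v-y_l|$. Hence
$$
|X_t-y_l+(1-t)w(y_l)|\ge(1-\ell)|x+v-y_l|-\ell r-2r^{1/4}>b ,
$$
and the particle misses the $l$th spike. For the spike that arrives at $y_*$, the argument of $\phi$ in \eqref{5.3} equals
$$
\Theta_t-\frac{(1-t)(V_t-w(y_*))}b .
$$
By \eqref{5.5} and \eqref{5.6}, it differs from $\Theta_{t_1}$ by at most $r^{-1/4}+2r\ell/b\le2r^{-1/4}$. The function $\phi$ is Lipschitz and has compact support. So, for large $r$, by \eqref{3.2},
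$$
\eps\mathcal R\ge\Lambda(\eps\phi-\eta m)(\Theta_{t_1})=\Lambda H(S,\Theta_{t_1}).
$$
On the exceptional event both sides are $O(\Lambda)$. Therefore, \eqref{5.11} yields
\begin{equation}\label{5.12}
\eps\,\bE\mathcal R\ge\eps+\tfrac32\kappa-o(1).
\end{equation}

Finally, by (b) for the children,
$$
\bE\int_0^{t_1}q_t\,dt\le t_1r^{3/2}=Sr^{4\beta-1/2}=o(1).
$$
It follows that
$$
(1-\tfrac\kappa{10})\,\bE\mathcal R\le\bE\int_0^1q_t\,dt\le(1+\tfrac\kappa{10})\,\bE\mathcal R+o(1).
$$
Since $(1-\frac\kappa{10})(1+\frac32\kappa)>1+\kappa$ and $(1+\frac\kappa{10})(1-\frac32\kappa)<1-\kappa$, claim (c) follows from \eqref{5.12} for large $r$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thmA} $(i)$]
Let $d=1$. By \eqref{5.1}, the quantity $M\tau^{1-\alpha p/2}$ is comparable to $r$ raised to the power
$$
2-\beta-(4-5\beta)(1-\alpha p/2).
$$
As $\beta\to0$, this exponent tends to $2(\alpha p-1)<0$. Fix $\beta$ for which it is negative. Then fix $r\ge\max\{r_0,8\}$ so large that Lemma \ref{lem2.1} applies. For every value of the shifts, $A$ has the regularity stated in the theorem.

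Solve \eqref{2.2} with initial law $\nu$, with the rule of depth $n$, and with the root sign $\pm1$. Let $J_n^\pm$ be the conditional expectation of $\int_0^1\sigma_t\,dt$ given all the shifts. The root is entered in tune, because $w=0$ and $|V_0|\le1$. By Proposition \ref{prop5.2},
$$
0\le J_n^\pm\le2\Lambda,\qquad \bE(J_n^+-J_n^-)\ge2\kappa .
$$
By Fatou's lemma, there is a value of the shifts for which $\limsup_n(J_n^+-J_n^-)\ge2\kappa$. We fix this value, so that $A$ becomes deterministic.

Choose a subsequence along which the upper limit is attained, and apply Lemma \ref{lem2.2} with $\pi=t$ to both signs. We obtain two solutions for which the values of $\bE|V_1|^2=\bE|V_0|^2+\bE|V_1-V_0|^2$ differ by at least $4\kappa$.

For $d>1$, take $a=A(t,x_1)I$. The extra components are driven by independent Wiener processes with the same scalar diffusivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} $(ii)$]
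As above, it suffices to treat $d=2$. The idea is to use the second position coordinate as the time variable.

Fix $\beta=1/20$ and $r\ge r_0$. Let $A$ be the random coefficient constructed above, extended by $A=1$ when its first argument is outside $[0,1)$. For a large number $R$, set
$$
a(x)=A(x_2/R,x_1)\,I,\qquad z_0=(0,Re_2).
$$
This coefficient is continuous on $\{x_2\notin R\cC\}$. The constants below may depend on $r$, but not on $R$, $n$, or the shifts.

\textit{Step 1: the controlled processes.} We construct a solution of \eqref{2.2} on $[0,2]$ starting from $z_0$, with a scalar diffusivity $\sigma$. Let $\varsigma$ be the first time at which $X^2=R$ or $|V-Re_2|=\sqrt R$. For large $R$ we have $\varsigma<2$, and up to this time $s=X^2/R$ can serve as a clock. Put
$$
\xi=X^1,\qquad U=RV^1/V^2 .
$$
In the clock $s$, system \eqref{2.2} becomes
$$
d\xi=U\,ds,\qquad dV=(2\sigma R/V^2)^{1/2}\,d\widetilde W_s ,
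$$
with a planar Wiener process $\widetilde W$. Let $\sigma$ be the diffusivity that the rule of depth $n$, with root sign $\pm1$, prescribes for the path $(\xi_s,U_s)$. The coefficients of this system are Lipschitz on each of finitely many intervals, so it has a unique strong solution up to the stopping time. Returning to the original clock defines $Z$ on $[0,\varsigma]$.

After $\varsigma$ we use the smooth scalar diffusivity $\zeta A+1-\zeta$. Here $\zeta=\zeta(x_2/R)\in[0,1]$ is a smooth function that vanishes near $\cC$ and equals $1$ at distance greater than $\tau^n$ from $\cC$. For each value of the shifts, the resulting processes satisfy the hypotheses of Lemma \ref{lem2.2} with $\pi=x_2$, $\mathcal K=R\cC$, and $\gamma_n=R\tau^n$.

\textit{Step 2: reduction to Proposition \ref{prop5.2}.} Define a probability measure by
$$
d\bQ=(V^2_\varsigma/R)\,d\bP .
$$
Given the shifts, the stopped process $V^2/R$ is a positive martingale that starts from $1$. So the shifts have the same law under $\bQ$ as under $\bP$. Since $V^2U=RV^1$ is a $\bP$-martingale, the stopped process $U$ is a $\bQ$-martingale. By It\^o's formula,
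$$
d\langle U\rangle_s=2\lambda_s\sigma_s\,ds,\qquad \lambda=R^3|V|^2\,(V^2)^{-5}=1+O(R^{-1/2}).
$$
If the process is stopped before $s=1$, we continue the auxiliary pair $(\xi,U)$ up to $s=1$ by the one-dimensional system \eqref{2.2}, with the same rule and an independent noise.

For large $R$, the pair $(\xi,U)$ satisfies (R1) under $\bQ$. It also satisfies (R2). Indeed, both its path up to $s$ and the density of $\bQ$ up to $s$ involve only the shifts of blocks that begin before $s$. The root is entered in tune, since $U_0=0$. By Proposition \ref{prop5.2} (c),
\begin{equation}\label{5.13}
\pm\,\bE^{\bQ}\int_0^1\lambda_s\sigma_s\,ds\ge\pm1+\kappa .
\end{equation}

\textit{Step 3: the limit.} By Doob's inequality, the event $\{\sup_{t\le2}|V_t-Re_2|<\sqrt R\}$ has $\bP$-probability at least $1-N/R$. On this event $ds/dt=1+O(R^{-1/2})$, and the particle crosses the strip $0\le x_2\le R$ once, in time $1+O(R^{-1/2})$. After that its diffusivity equals $1$. Moreover, $d\bQ/d\bP=1+O(R^{-1/2})$, and all the diffusivities are bounded. Hence
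$$
\bE\int_0^2\sigma_t\,dt=1+\bE^{\bQ}\int_0^1\lambda_s\sigma_s\,ds+O(R^{-1/2}).
$$
Fix $R$ so large that, by \eqref{5.13}, the values of the left-hand side for the two signs differ by at least $\kappa$ for all $n$. As in the proof of $(i)$, Fatou's lemma gives a value of the shifts for which this gap persists along a subsequence. Lemma \ref{lem2.2} then gives two solutions with different values of $\bE|V^1_2|^2$.
\end{proof}

\section{Proof of Corollary \ref{cor}}\label{sec6}

Let $Z^\pm$ be the two solutions in Theorem \ref{thmA} $(i)$. Choose $g\in C_0^\infty(\bR^{2d})$ such that $\bE g(Z_1^+)\ne\bE g(Z_1^-)$.

$(i)$ We regularize by conditioning, as in \cite{Gy}. Let $Z$ be either solution. Let $(\xi,\zeta)\in\bR^{2d}$ be independent of $Z$, with density $\varrho(z)=ce^{-\sqrt{1+|z|^2}}$. Set
$$
Z_t^{(n)}=Z_t+n^{-1}(\xi+t\zeta,\zeta),\qquad \varrho_{n,t}(z)=\varrho(n(x-tv),nv),
$$
$$
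a_n(t,z)=\bE\big[a(t,Z_t)\,\big|\,Z_t^{(n)}=z\big]=\frac{\bE\,a(t,Z_t)\varrho_{n,t}(z-Z_t)}{\bE\,\varrho_{n,t}(z-Z_t)} .
$$
Each derivative of $\varrho$ is bounded by a multiple of $\varrho$. So $a_n$ is regular, with the same $\delta$. Let $u_n$ be the corresponding solution.

We have $dX^{(n)}=V^{(n)}dt$ and $dV^{(n)}=dV$. By It\^o's formula and the definition of $a_n$,
$$
\bE g(Z_1^{(n)})-\bE u_n(0,Z_0^{(n)})=\bE\int_0^1\big(a^{ij}(t,Z_t)-a_n^{ij}(t,Z_t^{(n)})\big)D_{v_iv_j}u_n(t,Z_t^{(n)})\,dt=0 .
$$
Since $\nu$ has a density, the law of $Z_0^{(n)}$ tends to $\nu$ in total variation. Also, $|u_n|\le\sup|g|$. Hence $\int u_n(0,\cdot)\,d\nu\to\bE g(Z_1)$, and these limits differ for $Z^+$ and $Z^-$.

It remains to show that $a_n(t,z)\to a(t,z)$ for $t\notin\cC$. The coefficient $a$ is regular on a short time interval ending at $t$. By the support theorem \cite{SV_72} and the controllability of $\dot x=v$, $\dot v=u$, the law of $Z_t$ charges every ball. For $\gamma>0$, the values of $\varrho_{n,t}$ outside the ball of radius $\gamma$ are at most $Ne^{-n\gamma/4}$ times its values in the ball of radius $\gamma/8$. Thus the conditional law of $Z_t$ given $Z_t^{(n)}=z$ converges to the point mass at $z$. The claim follows from the continuity of $a(t,\cdot)$.

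$(ii)$ The bound \eqref{4.5} holds for $Z^\pm$ with $t=0$ and $T=1$, and $\rho_n\to0$ boundedly almost everywhere. If $G_n$ were bounded in $L_q(0,1)$ along a subsequence, for some $q>1$, then $\int u_n(0,\cdot)\,d\nu$ would converge along it to both $\bE g(Z_1^+)$ and $\bE g(Z_1^-)$. This is a contradiction. \qed

\end{document}
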